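\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lim}{lim}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Modularity of instanton partition functions]
{Stable maps, Baker-Akhiezer functions and the modularity of
instanton partition functions of type $ADE$}
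\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the generating function of the equivariant $\chi_y$-genera of the moduli spaces of $G$-instantons on $\C^2$ is modular for every simple group $G$ of type $A$, $D$ or $E$. After a normalization, its coefficients with respect to the framing parameters are meromorphic Jacobi forms of explicit index. In type $A$ such statements come from sums over Young diagrams or Gelfand-Zetlin patterns. We replace these sums by a recursion for the poles, whose solution at integral mass is a Baker-Akhiezer function for the affine root system. We also show that the partition function of parabolic instantons is self-dual, and that at the critical level it gives an eigenfunction of the elliptic Ruijsenaars operator of $G$.
\end{abstract}

\maketitle

\section{Introduction}

Generating functions attached to moduli spaces of instantons are expected to be modular. This is the form which $S$-duality takes in \cite{VW}. On the plane the expectation is very explicit. Let $G$ be a simply laced simple group with Coxeter number $h$. Let $M_n$ be the moduli space of $G$-bundles on $\PP^1\times\PP^1$ with second Chern class $n$, trivialized at infinity. It is smooth of dimension $2hn$. The rotations $(q,\kappa)$ of the plane act on it, and so do the elements $z$ of a maximal torus of $G$. Denote by $\chi_n$ its equivariant $\chi_y$-genus with $y=-t$, and set
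\[
Z=\sum_{n\ge0}t^{-hn}\chi_n\,p^n .
\]
This is a version of the five-dimensional Nekrasov partition function with adjoint matter \cite{Ne}.

The $\chi_n$ are rational functions, and modularity appears only when $Z$ is expanded in $z$. Let $\Lim_+Z$ be the limit of $Z$ as $z^\al\to0$ for all positive roots $\al$. With $\Exp$ the plethystic exponential, write
\begin{equation}\label{Emu}
\Exp\Bigl[\frac{(1-t)(1-tq\kappa)}{t(1-q)(1-\kappa)}\sum_{\al>0}z^\al\Bigr]
\frac{Z}{\Lim_+Z}=\sum_{\mu}E_\mu\,z^\mu ,
\end{equation}
where $\mu$ runs over the non-negative combinations of the simple roots. For $G=SL_2$, for instance, the first coefficient is
\begin{equation}\label{E1}
E_\al=\frac{\vt(t)\,\vt(tq\kappa)}{t\,\vt(q)\,\vt(\kappa)},\qquad
\vt(y)=\prod_{n\ge0}(1-p^ny)(1-p^{n+1}y^{-1}).
\end{equation}
Put $e(u)=e^{2\pi iu}$ and $q=e(\ep_1)$, $\kappa=e(\ep_2)$, $t=e(\ep_3)$, $p=e(\tau)$. The general prediction is that
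\begin{equation}\label{S}
E_\mu\Bigl(\frac{\ep}{\tau},-\frac1\tau\Bigr)
=e\Bigl(\frac{\frac12(\mu,\mu)\ep_1\ep_2+|\mu|\,\ep_3(\ep_1+\ep_2+\ep_3)}{\tau}\Bigr)E_\mu(\ep,\tau),
\end{equation}
where $|\mu|$ is the height of $\mu$. In physics $E_\mu$ is the elliptic genus of the strings of charge $\mu$ in the six-dimensional $(2,0)$ theory, and the exponent is their anomaly \cite{ST}. In type $A$ one resums Nekrasov's series over Young diagrams into finite sums of theta quotients \cite{HIKLV}. In types $D$ and $E$ modularity has served as an assumption from which the $E_\mu$ are computed \cite{DN}. We know of no earlier derivation of it from the moduli spaces.

The difficulty is visible in a simpler problem. Feigin, Jimbo and Miwa \cite{FJM} wrote the coefficients of the eigenfunctions of the difference Toda Hamiltonian as sums of factorized terms labelled by Gelfand-Zetlin patterns. By \cite{BrFi} the patterns are the fixed points on Laumon's resolution of the space of based quasi-maps to the flag variety. Instantons are based maps to an affine Grassmannian, so $Z$ is a relative of these eigenfunctions, with an affine root system and an extra parameter $t$. The same sums over patterns underlie the work on the deformations in type $A$ \cite{BFS,Neg,Sh,FOS}. For other groups no such resolution is known, and it is noted in \cite{BFS} that even the right formulation is then a problem.

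In this paper we prove \eqref{S} for all $G$ of type $A$, $D$ or $E$ (Theorem \ref{thm:main}). We define $\chi_n$ by logarithmic forms on the space of based stable maps, so that only honest bundles are counted. Point-like instantons are expected to contribute a factor independent of $z$, and any such factor cancels in \eqref{Emu}. We do not carry out the comparison with other compactifications.

The argument has three steps. We first pass to the partition function $J(z,x)$ of instantons with a parabolic structure along a line. Here the variables $x$ count the degree, and $p$ is a monomial in them. Localization on the space of stable maps gives all the poles of $J$ in $z$, together with a recursion for the residues. Next we put $t=q^k$ with $k$ a positive integer. We show that the recursion then forces a suitably normalized $J$ to be invariant under the affine Weyl group, acting on $z$ and $x$ at once, and to satisfy the same kind of conditions in $x$ as in $z$. This is the main step. Lastly, the invariance under translations makes the coefficients of $z^\mu$ elliptic in $x$, and the conditions in $x$ determine them in a modular invariant way. A specialization of $x$ gives $E_\mu$.

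Two further results come out of the second step. The normalized $J$ is symmetric under the exchange of $z$ and $x$, which exchanges $\kappa$ and $p$ (Theorem \ref{thm:dual}). After division by a series independent of $x$ except through $p$, it has a limit at $\kappa=1$, and the limit is an eigenfunction of the elliptic Ruijsenaars operator of $G$ (Theorem \ref{thm:stat}). A relation of the latter kind was proposed by Nekrasov and Shatashvili \cite{NS}. In type $A$ both properties were conjectured by Shiraishi \cite{Sh} for his explicit series; the limit $t\to0$ of that series is studied in \cite{DK}.

The method has two sources. The recursion is obtained as in Givental's work on quantum $K$-theory \cite{GL,Gi}, and it is of the type introduced by Zamolodchikov for conformal blocks (see \cite{Po} for $SL_2$ instantons). The use of $t=q^k$, of quasi-invariance and of Newton polytopes is taken from Chalykh's theory of Baker-Akhiezer functions for finite root systems \cite{Cha}.

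\section{Partition functions}\label{sec:2}

In this section we define the two partition functions and determine their poles.

\subsection{Root systems}\label{sec:roots}

Let $G$ be simple and simply connected of type $A$, $D$ or $E$. We denote its roots, root lattice, weight lattice and Weyl group by $\bar R$, $\bar Q$, $\bar P$, $\bar W$, and its simple roots by $\al_1,\dots,\al_r$. Roots have $(\al,\al)=2$. Put
\[
Q=\bar Q\oplus\Z\delta,\qquad R=\bar R+\Z\delta,\qquad (\delta,Q)=0,
\]
and let $\bar\ga\in\bar Q$ be the projection of $\ga\in Q$. Thus $R$ is the set of real affine roots, with simple roots $\al_0,\dots,\al_r$. A superscript $+$ indicates the positive roots or the cone which they generate. The height of $\ga$ is $|\ga|$, so that $|\delta|=h$.

The extended affine Weyl group $W$ is generated by the reflections $s_\beta$ ($\beta\in R$) and the translations $w_\nu(\ga)=\ga+(\nu,\ga)\delta$ ($\nu\in\bar P$). It is also generated by the $s_i=s_{\al_i}$ and some automorphisms of the affine Dynkin diagram. We set
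\[
N(w)=R^+\cap(-wR^+),\qquad \langle w\rangle=\sum_{\al\in N(w)}\al .
\]
One has $\langle s_\beta\rangle=|\beta|\beta$.

Let $z$ and $x$ be generic points of the torus $T=\Hom(Q,\C^\times)$. We write $z_i=z^{\al_i}$, $x_i=x^{\al_i}$ and
\[
\kappa=z^\delta,\qquad p=x^\delta .
\]
The restriction of $z$ to $\bar Q$ is $\bar z$. The group $W$ acts on functions by $w(z^\ga)=z^{w\ga}$, and likewise for $x$. The point $xq^\mu$ is defined by $(xq^\mu)^\ga=x^\ga q^{(\mu,\ga)}$. We use the symbols $(y)_n=\prod_{j=0}^{n-1}(1-q^jy)$ and
\[
\Exp[f(q,t,z)]=\exp\sum_{n\ge1}\frac1nf(q^n,t^n,z^n).
\]

For $\xi\in\Hom(Q,\mathbb R)$ set $v_\xi(\sum c_\ga z^\ga)=\min\{\xi(\ga)\mid c_\ga\ne0\}$, and extend $v_\xi$ to quotients. Here $q$ and $t$ count as constants. A rational function of $\bar z$ is \emph{bounded} if $v_\xi\ge0$ on it for all $\xi$ with $\xi(\delta)=0$.

A series $\sum c_\ga z^\ga$ over a field $\mathbb L$ is \emph{entire} if, for every $\xi$ with $\xi(\delta)=1$ and every $n$, it has only finitely many terms with $\xi(\ga)\le n$. The entire series are the analytic functions of $\bar z$ over the non-archimedean field $\mathbb L((\kappa))$. So they can be restricted to divisors, and a quotient of entire series without poles is entire. The group $W$ acts on them, and the $v_\xi$ with $\xi(\delta)=1$ are valuations. The same terms are used for series in $x$.

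\subsection{Stable maps}

Let $X$ be one of Kashiwara's schemes
\[
\Gr=G((v^{-1}))/G[v],\qquad \Fl=G((v^{-1}))/I,
\]
where $I\subset G[v]$ is the Iwahori subgroup at $v=0$. Put $R_\Gr=R^+\setminus\bar R$ and $R_\Fl=R^+$. We recall some standard facts \cite{Ka,KT,BFG}.

The torus $T$ acts on $X$. The base point $o$ lies in the big cell, an infinite dimensional affine space. Its coordinates have the weights $z^\beta$ ($\beta\in R_X$), each once, and positive powers of $\kappa$. The translates of the big cell by the affine Weyl group cover $X$. Moreover $X$ is an increasing union of $T$-stable open sets $X'$, each of which is a finite union of such translates and is a torsor, under a congruence subgroup of $G[[v^{-1}]]$, over a smooth variety.

Degrees of curves lie in $Q$ for $\Fl$, and in $Q/\bar Q=\Z$ for $\Gr$. The complete irreducible $T$-stable curves through $o$ are the rational curves $C_\beta$ ($\beta\in R_X$). The curve $C_\beta$ has degree $\beta$ and joins $o$ to $s_\beta o$. The maps $\PP^1\to\Gr$ of degree $n$ which send $\infty$ to $o$ form the space $M_n$ of the Introduction. For $\Fl$ one gets the bundles with a reduction to a Borel subgroup along the line $v=0$.

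Let $\cM_\ga$ be the stack of genus zero stable maps $C\to\PP^1\times X$ of degree $(1,\ga)$, such that $C\to\PP^1$ is an isomorphism near $\infty$ and this point goes to $o$ (cf.\ \cite{Br}). Let $\cN_\ga$ be the stack of one-pointed genus zero stable maps $f:C\to X$ of degree $\ga$ which send the marked point $c$ to $o$.

A torsor under a pro-unipotent group on a curve of genus zero has a unique section with a given value at a point. Hence based maps to $X'$ are the same as based maps to the underlying smooth variety, and we may compute deformations there. The bundle $f^*T_X$ is generated by global sections, because $X$ is homogeneous. So $H^1(C,f^*T_X(-c))=0$. It follows that $\cM_\ga$ and $\cN_\ga$ are smooth Deligne-Mumford stacks, in which the reducible curves form a normal crossing divisor $\partial$. On either stack put
\[
\mathcal C=\sum_j(-t)^j\,\Omega^j(\log\partial)(-\partial).
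\]
This is the usual representative of the motivic Chern class \cite{BSY} of the complement of $\partial$.

Let $\C^\times$ act on $\PP^1$, with weight $q$ on the cotangent line at $0$. We define
\[
\chi_\ga=\chi(\cM_\ga,\mathcal C)\in\C(q,z)[t].
\]
The Euler characteristic is defined by localization with respect to $\C^\times\times T$. This makes sense: a fixed stable map is a tree of covers of translates of the $C_\beta$ and of contracted components, there are finitely many types of such trees in each degree, and so the fixed locus is proper. The partition functions are
\[
Z=\sum_{n\ge0}t^{-hn}\chi_np^n\quad(X=\Gr),\qquad
J=\sum_{\ga\in Q^+}t^{-|\ga|}\chi_\ga x^\ga\quad(X=\Fl).
\]

\subsection{Recursion}

For $\beta\in R_X$ and $m\ge1$, let $H_{\beta,m}$ be the divisor $q^mz^\beta=1$, and let $\Res_{\beta,m}f$ be the restriction of $(1-q^mz^\beta)f$ to it. Put $\mathsf T=\sum_{\al\in R_X}z^\al$. The difference $\mathsf T-s_\beta\mathsf T$ is a finite sum. On $H_{\beta,m}$ we have $s_\beta(z^\al)=q^{m(\al,\beta)}z^\al$, and
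\[
K_{\beta,m}=\frac q{1-q}(\mathsf T-s_\beta\mathsf T)
\]
is a sum of monomials. The roots $\pm\beta$ contribute $\sum_{j=1}^{2m}q^jz^\beta$, and no other monomial is a power of $q$. In particular $1$ occurs once. We set
\[
c_{\beta,m}=(1-t)\prod_w\frac{1-tw}{1-w},
\]
where $w$ runs over the monomials of $K_{\beta,m}-1$.

Let $C$ be a Weyl chamber of $\bar R$. A bounded rational function of $\bar z$ with poles only on the $H_{\beta,m}$ is regular at the origin of the coordinates $z^\al$, where $\al$ runs over the simple roots for $C$. We denote its value there by $\Lim_C$, and by $\Lim_+$ if $C$ is dominant.

\begin{prop}\label{prop:rec}
{\rm(i)} We have $v_\xi(\chi_\ga)\ge0$ for all $\xi$, and $\Lim_C\chi_\ga$ is regular at $\kappa=0$.

{\rm(ii)} As a function of $\bar z$, $\chi_\ga$ has only simple poles, and they lie on the $H_{\beta,m}$.

{\rm(iii)} $\Res_{\beta,m}\chi_\ga=c_{\beta,m}\,s_\beta(\chi_{\ga-m\beta})$. Here $\chi_0=1$, and $\chi_\ga=0$ if $\ga$ is not effective.
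\end{prop}

\begin{proof}
We use the Lefschetz formula for Deligne-Mumford stacks (\cite{To}; see \cite{Gi} for stable maps). For a smooth stack $\mathcal Y$, an equivariant bundle $\mathcal V$ and a generic element $g$ of the torus, it reads
\[
\chi(\mathcal Y,\mathcal V)(g)=\int_{\mathcal Y^g}{\rm td}(\mathcal Y^g)\,
\frac{{\rm ch}_g\mathcal V}{{\rm ch}_g\Lambda_{-1}N^*}\,.
\]
Here $\mathcal Y^g$ classifies the points $y$ together with an isomorphism $gy\simeq y$, and $N^*$ is its conormal bundle. The Chern character ${\rm ch}_g$ is weighted by the eigenvalues of the isomorphism.

The sheaf $\Omega^j(\log\partial)(-\partial)$ has the standard resolution by the sheaves of $j$-forms on the normalized closed strata of $\partial$, twisted by sign characters. Apply the formula to each stratum. A conormal direction with eigenvalue $w$ and Chern root $a$ contributes $(1-twe^a)/(1-we^a)$. So $\chi_\ga$ is a polynomial in $t$ and in fractions $1/(1-w)$, where each $w\neq1$ is a root of unity times a fractional monomial in $q$ and $z$. Such a fraction has $v_\xi\ge0$. Its limit along a generic ray in $C$ is regular at $\kappa=0$. This proves (i), once (ii) is known.

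Let $\ga\ne0$. The fixed locus of $\C^\times$ in $\cM_\ga$ is $\cN_\ga$; the main component is constant and a tree is attached at $0$. The conormal bundle is $q+qL$, where $L$ is the cotangent line at the marked point. The first summand moves the node. The second smooths it, and is conormal to a branch of $\partial$. Therefore
\begin{equation}\label{loc}
\chi_\ga=\frac{1-tq}{1-q}\,\chi\Bigl(\cN_\ga,\ \mathcal C\cdot\frac{(1-t)qL}{1-qL}\Bigr).
\end{equation}

We first find the poles which involve $q$, by applying the Lefschetz formula to \eqref{loc}. They come from the factors $1-q\ell$, where $\ell$ is the eigenvalue on $L$. If the marked component is contracted, $\ell$ is a root of unity and the pole does not involve $z$. Otherwise the marked component is a totally ramified cover $f$ of some $C_\beta$, of some degree $m$. Then $\ell^m=z^\beta$ and $c_1(L)=0$, so we get a simple pole on $H_{\beta,m}$.

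Fix $\beta$, $m$, $\ell$, and put $q=\ell^{-1}$ everywhere except in the polar factor. By localization on the marked component, the dual of $H^0(f^*T_X(-c))$ has character $K_{\beta,m}$. The dual of the space of vector fields vanishing at $c$ has character $1+q$. If $\ga=m\beta$, the fixed locus in question is $B\mu_m$, with cotangent space $K_{\beta,m}-1-q$. If not, it is $B\mu_m\times(\cN')^z$, where $\cN'$ is the analogue of $\cN_{\ga-m\beta}$ with base point $s_\beta o$. Along it the cotangent bundle of $\cN_\ga$ is
\[
(K_{\beta,m}-1-q)+(q+qL'+T^*\cN').
\]
The branches of $\partial$ are the one with conormal line $qL'$ and those coming from $\cN'$. By \eqref{loc}, the second bracket contributes $s_\beta(\chi_{\ga-m\beta})$. This is regular on $H_{\beta,m}$, because $-\beta\notin R_X$. In both cases the polar part of \eqref{loc} is therefore
\[
\frac1m\cdot\frac{c_{\beta,m}\,s_\beta(\chi_{\ga-m\beta})}{1-q\ell}.
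\]
Since $(1-q^mz^\beta)/(1-q\ell)$ tends to $m$, we obtain (iii).

It remains to exclude poles on $z^\mu={\rm const}$, with $\mu\notin\Q\delta$. Expand \eqref{loc} in $q$. It suffices to show that the functions $\chi(\cN_\ga,\mathcal C\cdot L^n)$ have no such poles. We may replace $X$ by an open set $X'$ which contains all the $T$-fixed stable maps of degree $\ga$. Choose a cocharacter $\xi$ of $T$ with $\xi(\mu)=0$ and $\xi(\delta)>0$. We claim that the $\xi$-fixed locus in $\cN_\ga$ is proper.

Every point of a complete $\xi$-stable curve in $X'$ has limits under $\xi$ in both directions. In each of the finitely many charts of $X'$, all but finitely many coordinates have positive $\xi$-weight. These coordinates vanish at a point which has a limit in the chart in the expanding direction. The remaining coordinates describe an orbit of a finite dimensional unipotent subgroup of $G[v^{\pm1}]$. So all the $\xi$-fixed stable maps to $X'$ land in one projective Schubert variety $Y$. Conversely, a based stable map to $Y$ of degree $\ga$ degenerates under $T$ to a fixed one, and hence lands in $X'$. This proves the claim.

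Now localize to the $\xi$-fixed locus. As it is proper, all the denominators involve characters which are non-trivial on $\xi$. This excludes $z^\mu$, and (ii) follows.
\end{proof}

Let $\F$ be a field which contains $q$, $t$ and $\kappa$. We call a series $f=\sum f_\ga x^\ga$ with $f_\ga\in\F(\bar z)$ \emph{admissible} if its coefficients are bounded and satisfy the same conditions on the poles and residues as those of $J$. Admissible series in $p$ are defined in the same way, with $Z$ in place of $J$.

\begin{lem}\label{lem:unique}
An admissible power series in $x$ is the product of $J$ and a series with coefficients in $\F$. The same holds for series in $p$ and $Z$.
\end{lem}

\begin{proof}
A non-zero coefficient $f_\ga$ of minimal height has no poles and is bounded, so it lies in $\F$. Subtract $f_\ga x^\ga J$ and repeat.
\end{proof}

We normalize $J$ as follows. For a chamber $C$ put
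\[
\Lambda_C=\prod_{\beta\in R^+,\ \bar\beta>0}\frac{(qx^\beta)_\infty}{(qtx^\beta)_\infty}
\prod_{\beta\in R^+,\ \bar\beta<0}\frac{(t^{-1}x^\beta)_\infty}{(x^\beta)_\infty},
\]
where the sign of $\bar\beta$ is taken on $C$. Set
\begin{equation}\label{F}
F=\sum_{\ga\in Q^+}F_\ga x^\ga=\Lambda_+\,\frac{J}{\Lim_+J},\qquad
\Delta_X=\prod_{\beta\in R_X}\frac{(qz^\beta)_\infty}{(qtz^\beta)_\infty},
\end{equation}
and write $\Delta=\Delta_\Fl$. The $F_\ga$ lie in $\C(q,z)[t^{\pm1}]$. Hence an identity between finitely many of them holds for all $t$ if it holds for infinitely many values $t=q^k$.

\section{Baker-Akhiezer function}\label{sec:3}

In this section $t=q^k$ with $k\ge1$, and $\F$ is an algebraic closure of $\C(q,\kappa)$. We show that $F$ is invariant under $W$.

Now $\Delta_X=\prod_{\beta\in R_X}(qz^\beta)_k$ is entire, and $s_\beta\Delta_X/\Delta_X$ is rational. From the identity $(qty)_n/(qy)_n=(q^{n+1}y)_k/(qy)_k$ we get
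\begin{equation}\label{cres}
c_{\beta,m}=\Res_{\beta,m}\bigl(s_\beta\Delta_X/\Delta_X\bigr).
\end{equation}
This vanishes for $m>k$. Define actions of $W$ on $Q$ and on $\F(\bar z)$ by
\[
w\cdot\ga=w\ga+k\langle w\rangle,\qquad
w*f=z^{k\langle w\rangle}\frac{w(\Delta f)}{\Delta}=w(f)\prod_{\al\in N(w)}c(z^\al),
\]
where
\[
c(u)=\prod_{j=1}^k\frac{u-q^j}{1-q^ju}.
\]
On $H_{\beta,m}$ we have $z^{k\langle s_\beta\rangle}=t^{-m|\beta|}$. So a series $f$ is admissible if and only if its coefficients are bounded, their poles are simple and lie on the $H_{\beta,m}$ with $m\le k$, and
\begin{equation}\label{R}
f-x^{m\beta}\,s_\beta*f\ \text{ is regular on }H_{\beta,m}\qquad(\beta\in R^+,\ 1\le m\le k).
\end{equation}
The action $*$ affects only $z$.

\subsection{Rank one}

Let $V$ be the space of polynomials in $u$ over $\F$ of degree at most $k$, and put $\tilde P(u)=u^kP(u^{-1})$. Consider the conditions
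\begin{equation}\label{R1}
P=y^m\tilde P\quad\text{at }u=q^{-m}\qquad(|m|\le k).
\end{equation}
Those with $1\le m\le k$ imply the others. The solution is classical (see \cite{Cha}).

\begin{lem}\label{lem:one}
The polynomial
\[
\varphi(u,y)=\sum_{n=0}^k(-u)^nq^{n(n+1)/2}\frac{(q)_k}{(q)_n(q)_{k-n}}\,(q^{-k}y)_n\,(q^{n+1}y)_{k-n}
\]
satisfies \eqref{R1}. If $y$ is a non-zero element of an extension of $\F$ and $y\ne q^j$ for $|j|\le k$, then every solution of degree at most $k$ is a multiple of $\varphi$. We have $\varphi(u,y)=(uy)^k\varphi(u^{-1},y^{-1})$, and $\varphi(u,a)\neq0$ in $V$ for every $a\in\F$.
\end{lem}

\begin{proof}
Put $P=\sum c_nu^n$, $\la_n=q^{-n}$ and $b=q^{-k}y$. Then \eqref{R1} reads
\[
\sum_{n=0}^kc_n\bigl(\la_n^m-(b/\la_n)^m\bigr)=0\qquad(|m|\le k).
\]
Under our assumption the $2k+2$ numbers $\la_n$, $b/\la_n$ are distinct. The uniqueness follows from the Vandermonde determinant.

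Let $\pi$ be the monic polynomial with these roots. The sum of $\la^{m+k}/\pi'(\la)$ over the roots vanishes for $|m|\le k$, and $\la^k/\pi'(\la)$ changes sign under $\la\mapsto b/\la$. So $c_n=\la_n^k/\pi'(\la_n)$ is a solution. Clearing the denominators gives $\varphi$.

The polynomial $(uy)^k\varphi(u^{-1},y^{-1})$ is another solution with the same coefficient of $u^0$. Finally, the coefficients of $u^0$ and $u^k$ in $\varphi$ have no common zero.
\end{proof}

\subsection{One reflection}

Fix $i\in\{0,\dots,r\}$ and write $s=s_i$, $u=z_i$, $y=x_i$. We arrange a series as $f=\sum_\nu f_{[\nu]}x^\nu$, where $\nu$ runs over the non-negative combinations of the $\al_l$ with $l\neq i$. We allow each \emph{block} $f_{[\nu]}$ to be a Laurent series in $y$. The series is \emph{finite} if all its blocks are Laurent polynomials in $y$. For finite $f$ we set
\[
\sigma f=\sum_\ga(s*f_\ga)\,x^{s\cdot\ga}.
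\]
The involution $\sigma$ acts on each block separately. Put $P_\nu=(qu)_kf_{[\nu]}$ and $\tilde P_\nu=u^ks(P_\nu)$, where $s$ acts on $z$. Then $\tilde P_\nu=(qu)_k\,s*f_{[\nu]}$. A pole on $H_{\beta,m}$ with $\beta\ne\al_i$ is called \emph{outer}. We need three observations.

(a) Condition \eqref{R} for $\beta=\al_i$ says that every $P_\nu$ satisfies \eqref{R1}.

(b) The other conditions \eqref{R} express the residues of a block at the outer poles by blocks of smaller height. If a bounded coefficient $f_\ga$ has no outer poles, then $(qu)_kf_\ga\in V$.

(c) The map $\sigma$ preserves all the conditions \eqref{R}. At $y=q^{-j}$, the map $f\mapsto u^j\,s*f$ preserves the set of conditions with $\beta\ne\al_i$.

To check (c), apply $s*$ to the condition for the root $s\beta$. We find that $g=s*f$ makes $g-x^{m\,s\beta}s_\beta*g$ regular on $H_{\beta,m}$. In the case of $\sigma$, the action on $x$ turns $x^{m\,s\beta}$ into $x^{m\beta}$. In the second case we use $x^{m\,s\beta}=q^{jm(\beta,\al_i)}x^{m\beta}$, and $s_\beta(u^j)=q^{jm(\beta,\al_i)}u^j$ on $H_{\beta,m}$. Finally \eqref{R1} is invariant under $(P,y)\mapsto(\tilde P,y^{-1})$.

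\begin{lem}\label{lem:refl}
There is a series $g_i$ with blocks in $\F((y))$ such that $f=g_iJ$ is finite, $P_0=\varphi$, $\sigma f=f$, and
\begin{equation}\label{Rx}
f=u^j\,s*f\quad\text{at }y=q^{-j}\qquad(|j|\le k).
\end{equation}
\end{lem}

\begin{proof}
By (a), (b) and Lemma \ref{lem:one} we can arrange $P_0=\varphi$. This block is fixed by $\sigma$, and it satisfies \eqref{Rx} by Step 4 below. Suppose that the blocks of height less than $|\nu|$ have the required properties. Multiplication by $1+g(y)x^\nu$, with $g\in\F((y))$, adds $g\varphi$ to $P_\nu$. It changes no other block of height at most $|\nu|$. We use this freedom to correct $P_\nu$.

\emph{Step 1.} By (b), only finitely many coefficients of $P_\nu$ have outer poles. So $P_\nu=P'+P''$, where $P'$ is a Laurent polynomial in $y$ and $P''\in V((y))$. By (a), $P''$ solves an inhomogeneous system of $k$ linear equations over $\F(y)$ in $k+1$ unknowns. The solutions of the homogeneous system are the multiples of $\varphi$. Hence $P''\in V\otimes\F(y)+\F((y))\varphi$. After a correction we may assume that $P''$ is rational in $y$.

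\emph{Step 2.} Suppose that $P_\nu$ has a pole of order $N$ at $y=a\ne0$. Put $y=a(1+\varepsilon)$ and
\[
P_\nu=\varepsilon^{-N}(A+\varepsilon B+\cdots),\qquad A\in V.
\]
We claim that $A$ is a multiple of $\varphi(u,a)$. Unless $a=q^{-j}$ with $|j|\le k$, this follows from Lemma \ref{lem:one}. In the remaining case, the first two orders of \eqref{R1} give
\begin{equation}\label{orders}
A-u^j\tilde A=0,\qquad B-u^j\tilde B=mA\qquad\text{at }u=q^{-m},\ |m|\le k.
\end{equation}
Let $S_\cup$ and $S_\cap$ be the union and the intersection of the integer intervals $[0,k]$ and $[j,j+k]$. They have $k+1+|j|$ and $k+1-|j|$ elements. The Laurent polynomial $A-u^j\tilde A$ has exponents in $S_\cup$ and has $2k+1$ zeros, so it vanishes. Therefore the exponents of $A$ lie in $S_\cap$.

The function $G=B-u^j\tilde B$ has no outer poles. For $N\ge2$ this holds because $B\in V$. For $N=1$ it follows from (b), (c) and the identity \eqref{Rx} for the lower blocks. By boundedness, $G$ is a Laurent polynomial in $u$ with exponents in $S_\cup$. So the sequence
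\[
m\longmapsto G(q^{-m})-mA(q^{-m})
\]
is a combination of the $2k+2$ sequences $q^{-mn}$ ($n\in S_\cup$) and $mq^{-mn}$ ($n\in S_\cap$). These form a basis of the solutions of a linear recurrence of order $2k+2$. By \eqref{orders} our sequence vanishes at $2k+1$ consecutive integers. Thus it is unique up to a scalar, and so is $A$. The expansion of $\varphi$ at $y=a$ also satisfies \eqref{orders}, with $A=\varphi(u,a)\ne0$. This proves the claim.

Subtracting a multiple of $\varepsilon^{-N}\varphi$ lowers the order of the pole, and creates no pole at other finite points. After finitely many corrections, $P_\nu$ is a Laurent polynomial in $y$.

\emph{Step 3.} By (b) and (c), the block $\nu$ of $\sigma f-f$ has no outer poles and satisfies (a). So it equals $g\varphi/(qu)_k$, and $g$ is a Laurent polynomial by the last statement of Lemma \ref{lem:one}. Adding $g\varphi/2$ to $P_\nu$ makes the block invariant under $\sigma$.

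\emph{Step 4.} Put $y=q^{-j}$. As in Step 2, $P_\nu-u^j\tilde P_\nu$ has no outer poles, and so it is a Laurent polynomial in $u$ with exponents in $S_\cup$. By \eqref{R1} it has $2k+1$ zeros. Hence it vanishes, which is \eqref{Rx} for this block.
\end{proof}

\subsection{The affine Weyl group}

The factors $g_i$ are not explicit, and they depend on $i$. We now show that the normalization \eqref{F} works for all $i$ at once. Set
\[
\Pi=\bigcap_{w\in W}w\cdot Q^+ .
\]
If $\xi(\delta)=1$ and $\xi\ge0$ on $wQ^+$, then $v_\xi(\Delta)=k\xi(\langle w\rangle)$. Therefore $\ga\in\Pi$ if and only if
\begin{equation}\label{Pi}
\xi(\ga)\ge v_\xi(\Delta)=k\sum_{\beta\in R^+}\min(0,\xi(\beta))\qquad\text{whenever }\xi(\delta)=1.
\end{equation}
A series supported on $\Pi$ is entire. For $\mu\in Q$ define
\begin{equation}\label{T}
(T_\mu g)(x)=z^\mu t^{-|\mu|}g(xq^\mu).
\end{equation}
We call an entire series $g(x)$ \emph{quasi-invariant} if
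\begin{equation}\label{QI}
g=T_{m\beta}\,g\quad\text{on }q^mx^\beta=1\qquad(\beta\in R,\ |m|\le k).
\end{equation}
The conditions with $\beta\in R^+$ and $m\ge1$ imply the others.

\begin{prop}\label{prop:BA}
{\rm(i)} $\Lim_CF=\Lambda_C$ for every chamber $C$.

{\rm(ii)} $F_{w\cdot\ga}=w*F_\ga$ for all $w\in W$. In particular $F$ is supported on $\Pi$.

{\rm(iii)} $F$ is quasi-invariant, and satisfies \eqref{Rx} for every $i$.
\end{prop}

\begin{proof}
Put $r_C=(\Lim_CJ)/\Lambda_C$. This is a power series in $x$ with constant term $1$. Fix $i$, and let $f=g_iJ$ be as in Lemma \ref{lem:refl}. Let $\mathcal G_i$ be the multiplicative group of the finite series over $\F$ whose block $0$ equals $1$. The reflection $s=s_i$ acts on it through $x$.

The limit $\Lim_Cf_{[0]}$ equals $(qy)_k$ if $\bar\al_i>0$ on $C$, and $(q^{-k}y)_k$ otherwise. In both cases it is the factor of $\Lambda_C$ which belongs to $\al_i$. Take the limit in \eqref{Rx}, with $j>0$ in the first case and $j<0$ in the second. Since $u^j\to0$, we see that $\Lim_Cf$ vanishes at the zeros of this factor. Hence $\Lim_Cf/\Lim_Cf_{[0]}$ lies in $\mathcal G_i$. By $\sigma f=f$, the reflection $s$ sends it to the corresponding series for $sC$. The product of the other factors of $\Lambda_C$ has the same two properties. Consequently
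\begin{equation}\label{equiv}
g_ir_C\in\mathcal G_i,\qquad s(g_ir_C)=g_ir_{sC}.
\end{equation}

It follows that $s_i(r_C/r_{C'})=r_{s_iC}/r_{s_iC'}$ for all $i$, coefficient by coefficient. The translations fix the chambers. So the support of $r_C/r_{C'}$ is a subset of $Q^+$ which is stable under all $w_\nu$ with $\nu\in\bar Q$. Such a set lies in $\Z_{\ge0}\delta$. Therefore $r_C/r_{C'}$ is a series in $p$, and it is fixed by all reflections. If $C'=s_\al C$, then $s_\al$ sends it to its inverse, so it equals $1$. Thus all the $r_C$ are equal to one series $r$. Since $F=J/r$, this proves (i).

By \eqref{equiv}, $g_ir$ is an $s_i$-invariant element of $\mathcal G_i$. Hence $F=f/(g_ir)$ is finite, is fixed by $\sigma$ and satisfies \eqref{Rx}. This gives (ii) for the simple reflections. A diagram automorphism in $W$ sends $F$ to an admissible series, which has the same limits by (i). By Lemma \ref{lem:unique} it fixes $F$. This proves (ii).

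Transporting \eqref{Rx} by $W$, we get $F=z^{m\beta}\,s_\beta*F$ on $q^mx^\beta=1$. By (ii), $s_\beta*F$ is also obtained by letting $s_\beta$ act on $x$ and multiplying by $x^{k\langle s_\beta\rangle}$. On the divisor this gives $t^{-m|\beta|}F(xq^{m\beta})$, and (iii) follows.
\end{proof}

\section{Modularity}\label{sec:4}

In this section we expand the partition functions in $\bar z$, using the coordinates $z_1,\dots,z_r$. The parameter $t$ is generic unless we specify it. Define $\Phi_\mu$ by
\[
\Gamma=\Exp\Bigl[\frac{(1-t)(1-tq)}{t(1-q)(1-\kappa)}\sum_{\al\in\bar R^+}z^\al\Bigr],
\qquad
\Gamma\,\frac{J}{\Lim_+J}=\sum_{\mu\in\bar Q^+}\Phi_\mu z^\mu .
\]
Each $\Phi_\mu$ is a power series in $x$ over $\C(q,\kappa)[t^{\pm1}]$. We set $\Phi_\mu=0$ for $\mu\notin\bar Q^+$, and
\[
\Xi_\mu=\prod_{\beta\in\bar R^+}\prod_{m=1}^{|\mu|}\vt(q^mx^\beta).
\]

\begin{lem}\label{lem:ell}
The series $\Xi_\mu\Phi_\mu$ is entire, and
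\begin{equation}\label{period}
w_\nu(\Phi_\mu)=\kappa^{-(\nu,\mu)}\Phi_\mu\qquad(\nu\in\bar P).
\end{equation}
For $\beta\in\bar R^+$ and $m\ge1$, on the divisor $q^mx^\beta=1$ we have
\begin{equation}\label{ellrec}
\vt(q^mx^\beta)\,\Phi_\mu
=t^{-m|\beta|}\,\vt(t)\prod_{(\al,j)}\frac{\vt(tq^jx^\al)}{\vt(q^jx^\al)}\cdot s_\beta(\Phi_{\mu-m\beta}).
\end{equation}
The product is over the pairs $(\al,j)\ne(\beta,m)$ with $\al\in N(s_\beta)$ and $1\le j\le m(\al,\beta)$.
\end{lem}

\begin{proof}
First let $t=q^k$ with $k\ge|\mu|$. Write $\Gamma F=\sum_\mu\Theta_\mu z^\mu$. The $\Theta_\mu$ are supported on $\Pi$, and
\[
\Phi_\mu=\Theta_\mu/\Theta_0,\qquad
\Theta_0=\Lambda_+=\prod_{\al\in\bar R^+}\prod_{j=1}^k\vt(q^jx^\al).
\]
Let $w=w_\nu$ with $\nu$ dominant. Then $N(w)$ consists of the roots $\al+n\delta$ with $\al\in\bar R^+$ and $0\le n<(\nu,\al)$. Since
\[
\frac{c(u)}{c(0)}=\Exp\Bigl[-\frac{(1-t)(1-tq)}{t(1-q)}\,u\Bigr],
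\]
we have $w(\Gamma)/\Gamma=\prod_{\al\in N(w)}c(z^\al)/c(0)$. Proposition \ref{prop:BA}(ii) now gives
\[
\Theta_\mu=c(0)^{\#N(w)}\kappa^{(\nu,\mu)}x^{k\langle w\rangle}w(\Theta_\mu).
\]
Division by the same equation for $\mu=0$ yields \eqref{period}, as the dominant weights generate $\bar P$.

For $\beta\in\bar R^+$ and $1\le m\le k$, the quasi-invariance of $F$ says that
\[
\Theta_\mu=t^{-m|\beta|}s_\beta(\Theta_{\mu-m\beta})\qquad\text{on }q^mx^\beta=1.
\]
On this divisor $x^{s_\beta\al}=q^{m(\al,\beta)}x^\al$. We compute $s_\beta\Theta_0/\Theta_0$ by means of
\[
\prod_{j=1}^k\frac{\vt(q^{n+j}y)}{\vt(q^jy)}=\prod_{j=1}^n\frac{\vt(tq^jy)}{\vt(q^jy)},
\]
and obtain \eqref{ellrec}. The zeros of $\Theta_0$ are simple, and they are the translates of these divisors. The right hand side of \eqref{ellrec} vanishes for $m>|\mu|$. So $\Xi_\mu\Phi_\mu$ is entire.

By \eqref{period}, each translation multiplies $\Xi_\mu\Phi_\mu$ by a monomial in $x,q,\kappa$, with a sign, which does not depend on $k$. This is a system of linear relations between the coefficients, so it holds for generic $t$. These relations force the series to be entire. After clearing the denominators, \eqref{ellrec} is also a system of relations between finitely many coefficients each. So it holds for generic $t$ as well.
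\end{proof}

Introduce additive variables by $x^\al=e((a,\al))$ for $\al\in\bar Q$, where $a\in\bar Q\otimes\C$, and by
\[
q=e(\ep_1),\qquad\kappa=e(\ep_2),\qquad t=e(\ep_3),\qquad p=e(\tau).
\]
Let $I$ be a quadratic form on a complex vector space with a given lattice. A meromorphic function $\phi(\mathbf u,\tau)$ is a \emph{Jacobi form of weight $0$ and index $I$} if it is periodic in $\mathbf u$ with respect to the lattice and
\[
\phi(\mathbf u,\tau+1)=\phi(\mathbf u,\tau),\qquad
\phi(\mathbf u/\tau,-1/\tau)=e(I(\mathbf u)/\tau)\,\phi(\mathbf u,\tau).
\]
The usual quasi-periodicity in the direction of $\tau$ follows from these conditions.

\begin{prop}\label{prop:jac}
The series $\Phi_\mu$ is the expansion at $p=0$ of a Jacobi form in $(a,\ep_1,\ep_2,\ep_3)$, for the lattice $\bar P\oplus\Z^3$, of weight $0$ and index
\[
I_\mu=\ep_2\Bigl((a,\mu)+\frac{(\mu,\mu)}2\ep_1\Bigr)+|\mu|\,\ep_3(\ep_1+\ep_3).
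\]
The function $\Xi_\mu\Phi_\mu$ has poles only where $\ep_1$ or $\ep_2$ lies in $\Q+\Q\tau$.
\end{prop}

\begin{proof}
We have $\Phi_0=1$. Let $\mu\ne0$, and assume the statement for smaller heights.

We begin with uniqueness. Given the lower terms, two functions with the properties of Lemma \ref{lem:ell} differ by an entire solution of \eqref{period}. The Fourier coefficients of the difference show that it is zero. This argument applies to series in $p$. It also applies to meromorphic functions of $a$, periodic under $\bar P$, for fixed $\tau$ and $\ep_1,\ep_2\notin\Q+\Q\tau$.

Consider the ring of holomorphic functions of $(q,\kappa,t,p)\in(\C^\times)^3\times\{|p|<1\}$ whose Taylor coefficients in $p$ are Laurent polynomials. Let $\mathbb M$ be its field of fractions. It is a subfield of $\C(q,\kappa,t)((p))$, and also a field of meromorphic functions. The transformation law of $\Xi_\mu\Phi_\mu$ is that of a theta function with a positive definite quadratic form. Hence
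\[
\Xi_\mu\Phi_\mu=\sum_lb_l\,\theta_l(x),\qquad b_l\in\C(q,\kappa,t)((p)),
\]
where the $\theta_l$ are finitely many classical theta series. Clear the denominators in \eqref{ellrec} and take the Fourier coefficients on the divisors. By induction this gives a system of linear equations for the $b_l$ over $\mathbb M$. Its solution is unique, so $b_l\in\mathbb M$. Thus $\Phi_\mu$ is a meromorphic function with the properties of Lemma \ref{lem:ell}.

Suppose that some $b_l$ has a pole along a hypersurface which is not contained in the set where $\ep_1$ or $\ep_2$ is in $\Q+\Q\tau$. By induction, the leading term of $\Phi_\mu$ along it satisfies \eqref{ellrec} with zero right hand side. It vanishes by uniqueness, which is a contradiction.

It remains to prove the transformation law. Put $\theta(u)=e(-u/2)\vt(e(u))$. Under $(u,\tau)\mapsto(u/\tau,-1/\tau)$ this function is multiplied by $e(u^2/2\tau)$ and by a factor depending only on $\tau$. Let $\Sigma$ be the set of all pairs $(\al,j)$ with $\al\in N(s_\beta)$ and $1\le j\le m(\al,\beta)$, and put $u_{\al,j}=(a,\al)+j\ep_1$. The set $\Sigma$ has $m(\langle s_\beta\rangle,\beta)=2m|\beta|$ elements. So \eqref{ellrec} becomes
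\begin{equation}\label{add}
\theta(u_{\beta,m})\,\Phi_\mu(a)=\theta(\ep_3)\prod_{\Sigma\setminus\{(\beta,m)\}}
\frac{\theta(u_{\al,j}+\ep_3)}{\theta(u_{\al,j})}\cdot\Phi_{\mu-m\beta}(s_\beta a)
\end{equation}
on the hyperplane $u_{\beta,m}=0$. There $s_\beta a=a+m\ep_1\beta$, and consequently
\[
I_\mu(a)-I_{\mu-m\beta}(s_\beta a)=m|\beta|\,\ep_3(\ep_1+\ep_3).
\]
On the same hyperplane, the involution $(\al,j)\mapsto(-s_\beta\al,\,m(\al,\beta)+1-j)$ of $\Sigma$ sends $u_{\al,j}$ to $\ep_1-u_{\al,j}$. Therefore
\[
\sum_\Sigma\frac{(u_{\al,j}+\ep_3)^2-u_{\al,j}^2}2=m|\beta|\,\ep_3(\ep_1+\ep_3).
\]
The factors depending only on $\tau$ cancel between the two sides of \eqref{add}. It follows that
\[
\Phi'_\mu=e(-I_\mu/\tau)\,\Phi_\mu(a/\tau,\ep/\tau,-1/\tau)
\]
also satisfies \eqref{add}, and it has the same possible poles in $a$. The term $\ep_2(a,\mu)$ of $I_\mu$ makes $\Phi'_\mu$ periodic under $\bar P$ and gives it the multiplier \eqref{period}. By uniqueness $\Phi'_\mu=\Phi_\mu$.
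\end{proof}

We now return to instantons without parabolic structure. The following is our main theorem.

\begin{thm}\label{thm:main}
Let $G$ be of type $A$, $D$ or $E$. Each coefficient $E_\mu$ in \eqref{Emu} is the expansion at $p=0$ of a meromorphic Jacobi form in $(\ep_1,\ep_2,\ep_3)$, for the lattice $\Z^3$, of weight $0$ and index
\[
\frac{(\mu,\mu)}2\,\ep_1\ep_2+|\mu|\,\ep_3(\ep_1+\ep_2+\ep_3).
\]
It is the value of $\Phi_\mu$ at $x_1=\dots=x_r=t$, $x^\delta=p$.
\end{thm}

\begin{proof}
Let $t=q^k$. Put $\bar\Delta=\prod_{\al\in\bar R^+}(qz^\al)_k$, so that $\Delta=\bar\Delta\,\Delta_\Gr$. Set
\[
f=\bar\Delta\,F\big|_{x_1=\dots=x_r=t}.
\]
This is a power series in $p$, because $F$ is entire in $x$. We show that it is admissible.

Its poles are simple and lie on the $H_{\beta,m}$ with $\beta\in R_\Gr$. By \eqref{Rx} with $j=-k$, it is invariant under $s_1,\dots,s_r$. We have $v_\xi(f)\ge0$ if $\xi(\delta)=0$ and $\xi$ is dominant, and so $f$ is bounded by the invariance. Condition \eqref{R} says that
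\[
\Delta F=(t^{-|\beta|}x^\beta)^m\,s_\beta(\Delta F)\qquad\text{on }H_{\beta,m},
\]
where $s_\beta$ acts on $z$. For $\beta=\bar\beta+n\delta$, the specialization turns $t^{-|\beta|}x^\beta$ into $(t^{-h}p)^n$, and $\Delta F$ into $\Delta_\Gr f$. By \eqref{cres}, this is the recursion for $Z$.

The limit $\Lim_+f$ is the value of $\Lambda_+$, which is an invertible series in $p$. Lemma \ref{lem:unique} gives $Z/\Lim_+Z=f/\Lim_+f$, that is,
\[
\frac{\Gamma}{\bar\Delta}\cdot\frac{Z}{\Lim_+Z}=\sum_\mu z^\mu\,\Phi_\mu\big|_{x_1=\dots=x_r=t}.
\]
The factor $\Gamma/\bar\Delta$ is the plethystic exponential in \eqref{Emu}, because
\[
\frac{(1-t)(1-tq)}{t(1-q)(1-\kappa)}+\frac{q(1-t)}{1-q}=\frac{(1-t)(1-tq\kappa)}{t(1-q)(1-\kappa)}.
\]
Hence $\Xi_\mu E_\mu=\Xi_\mu\Phi_\mu$ at $x_1=\dots=x_r=t$. This holds for all $k$, and so for generic $t$.

The specialization is the restriction to the subspace $a=\ep_3\rho$, where $\rho\in\bar P$ is the Weyl vector. This subspace is not contained in the polar set of $\Phi_\mu$. The theorem now follows from Proposition \ref{prop:jac}.
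\end{proof}

\noindent{\it Example.}
For a simple root $\mu=\al_i$ of $G$, the conditions of Lemma \ref{lem:ell} give
\[
\Phi_{\al_i}=\frac{\vt(t)\,\vt(tq)\,\vt(\kappa qx_i)}{t\,\vt(q)\,\vt(\kappa)\,\vt(qx_i)}.
\]
At $x_i=t$ this is \eqref{E1}. As a check take $G=SL_2$, where $M_1=\C^2\times(\C^2\setminus0)/\{\pm1\}$. Resolving the cone, we get
\[
\chi_1=\frac{(1-tq)(1-t\kappa)}{(1-q)(1-\kappa)}
\sum_\pm\frac{1-tz^{\mp\al}}{1-z^{\mp\al}}\cdot\frac{(1-t)q\kappa z^{\pm\al}}{1-q\kappa z^{\pm\al}}.
\]
The coefficient of $z^\al$ in the sum is $(1-t)(1+q\kappa)(t-q^{-1}\kappa^{-1})$. The resulting coefficient of $z^\al$ in $t^{-2}\chi_1$ agrees with the coefficient of $p$ in \eqref{E1}.

\section{Duality and the stationary limit}\label{sec:5}

In this section we derive two more consequences of Proposition \ref{prop:BA}. Both rest on the following lemma, in which $t=q^k$. The coefficients belong to a field containing $\C(q,\bar z)$, and $\kappa$ is either an indeterminate or equal to $1$.

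\begin{lem}\label{lem:string}
Let $g=\sum_{\ga\in\Pi}g_\ga x^\ga$ be quasi-invariant.

{\rm(i)} If $g_{n\delta}=0$ for all $n$, then $g=0$.

{\rm(ii)} If the coefficients lie in $\C(q,z)$ and all $g_{n\delta}$ are regular at $\kappa=1$, then all $g_\ga$ are regular at $\kappa=1$.
\end{lem}

\begin{proof}
Let $U$ be the set of $\ga$ for which $g_\ga$ is non-zero in case (i), or singular in case (ii). On a string $\ga+\Z\beta$ with $\beta\in R$, condition \eqref{QI} reads
\[
\sum_ng_{\ga+n\beta}\bigl(q^{-nm}-(bq^n)^m\bigr)=0\quad(|m|\le k),\qquad
b=z^\beta t^{-|\beta|}q^{(\beta,\ga)}.
\]
The numbers $q^{-n}$ and $bq^n$ are all distinct, and remain so at $\kappa=1$. By the Vandermonde determinant, any $k$ coefficients on the string are combinations of the others, with factors regular at $\kappa=1$. So a string which meets $U$ contains at least $k+1$ points of $U$.

Suppose that $U$ is not empty. On the affine space $\xi(\delta)=1$ consider the concave piecewise linear function $\phi(\xi)=\min_{\ga\in U}\xi(\ga)$. At a generic point of a wall $\xi(\beta)=0$, the minimum is attained on the whole intersection of $U$ with one string. So the slope of $\phi$ jumps there by at least $k\beta$. The slope of $v_\xi(\Delta)$ jumps by exactly $k\beta$, and is constant off the walls. Hence $\phi(\xi)-v_\xi(\Delta)$ is concave. It is non-negative by \eqref{Pi}, so it is constant. On the fundamental alcove $v_\xi(\Delta)=0$, and thus $\phi$ is constant there. This means that $U$ contains a multiple of $\delta$, contrary to the assumption.
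\end{proof}

\begin{thm}\label{thm:dual}
Expand $\psi(z,x)=\Delta(z)F(z,x)$ as a power series in $z_0,\dots,z_r$ and $x_0,\dots,x_r$. Then
\[
\psi(z,x)=\psi(x,z).
\]
\end{thm}

\begin{proof}
We may assume $t=q^k$. By Proposition \ref{prop:rec}, each $\Delta F_\ga$ is entire in $z$, and $v_\xi(\Delta F_\ga)\ge v_\xi(\Delta)$ whenever $\xi(\delta)=1$. So $\psi$ is supported on $\Pi\times\Pi$. It is quasi-invariant in $x$ by Proposition \ref{prop:BA}. The series $\psi^*(z,x)=\psi(x,z)$ is quasi-invariant in $x$ by \eqref{R}.

Apply Lemma \ref{lem:string}(i) over the field of fractions of $\C(q)[[z_0,\dots,z_r]]$. We obtain $\psi^*=b\psi$, where $b$ depends on $x$ only through $p$. Since $b^*=b^{-1}$, it depends on $z$ only through $\kappa$. We have to show that $b=1$.

Denote by $w^z$ and $w^x$ the actions $\ga\mapsto w\cdot\ga$ on the exponents of $z$ and $x$. They commute with multiplication by $b$. Proposition \ref{prop:BA}(ii) says that $w^zw^x\psi=\psi$. Therefore
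\begin{equation}\label{swap}
(w^z\psi)^*=w^x\psi^*=b\,w^x\psi=b\,(w^{-1})^z\psi .
\end{equation}
Take $w=w_{n\nu}$, with $\nu\in\bar P$ inside a chamber $C$, and let $n\to\infty$. The series $w(F_\ga)$ tends to $\Lim_CF_\ga$, coefficient by coefficient. Further,
\[
c(0)^{-\#N(w)}\,w^z\Delta=\prod_{\al\in N(w)}(q^{-k}z^\al)_k\prod_{\al\in R^+\setminus N(w)}(qz^\al)_k
\ \longrightarrow\ \Lambda_{-C}(z).
\]
By Proposition \ref{prop:BA}(i), $c(0)^{-\#N(w)}w^z\psi$ tends to $\Lambda_{-C}(z)\Lambda_C(x)$. For $w^{-1}$ the chambers $C$ and $-C$ are exchanged, and $\#N(w^{-1})=\#N(w)$. So in the limit \eqref{swap} gives $b=1$.
\end{proof}

We turn to the limit $\kappa\to1$. For $\pi\in\bar R$ put
\begin{gather*}
a_\pi=\prod_{\al\in\bar R,\ (\al,\pi)>0}\frac{\vt(t^{-1}x^\al)}{\vt(x^\al)},\\
A_\pi=a_\pi\,\frac{\vt(t^{-1}qx^\pi)}{\vt(qx^\pi)},\qquad
B_\pi=a_\pi\,\frac{\vt(t^{-1})\,\vt(t^{h-1}qx^\pi)}{\vt(t^{h-1})\,\vt(qx^\pi)}.
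\end{gather*}
With $T_\pi$ as in \eqref{T}, set
\[
\cD=\sum_{\pi\in\bar R}\cD_\pi,\qquad\cD_\pi=A_\pi T_\pi-B_\pi .
\]
This is the elliptic Ruijsenaars operator attached to the highest root \cite{Che,KH}, with coupling parameter $t^{-1}$. The scalars in \eqref{T} come from conjugation by a plane wave.

\begin{lem}\label{lem:D}
Let $t=q^k$ with $k\ge2$, and let $\kappa=1$. Then $\cD$ preserves the space of quasi-invariant series supported on $\Pi$.
\end{lem}

\begin{proof}
The sum of the roots $\al$ with $(\al,\pi)>0$ is $(h-1)\pi$. Using $\vt(py)=-y^{-1}\vt(y)$, we get $w_\nu(A_\pi)=t^{h(\nu,\pi)}A_\pi$ and $w_\nu(B_\pi)=B_\pi$. Extend the notation to $\pi\in R$ by $A_{\pi+\delta}=t^hA_\pi$ and $B_{\pi+\delta}=B_\pi$. Then for all $w\in W$
\[
w(A_\pi)=A_{w\pi},\qquad w(B_\pi)=B_{w\pi},
\]
and $A_\pi-B_\pi$ is regular on $qx^\pi=1$. Since $\kappa=1$, we have $T_\delta=t^{-h}$, so $\cD_\pi$ depends only on $\bar\pi$.

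Fix $\beta\in R$. We may sum $\cD_\pi$ over a translate of $\bar R$ which contains $\beta$. This set is stable under $s_\beta$. Let $g$ be quasi-invariant. Condition \eqref{QI} at the point $xq^\pi$ gives
\begin{equation}\label{shift}
T_\pi g=T_{s_\beta\pi+m\beta}\,g\quad\text{on }q^mx^\beta=1,\qquad\text{if }|m-(\pi,\beta)|\le k.
\end{equation}

We first show that $\cD g$ has no poles. On $x^\beta=1$, the residues of $\cD_\pi g$ and $\cD_{s_\beta\pi}g$ cancel by \eqref{shift}. On $qx^\beta=1$, only the term
\begin{equation}\label{Dbeta}
\cD_\beta g=A_\beta(T_\beta g-g)+(A_\beta-B_\beta)g
\end{equation}
can be singular, and it is regular by \eqref{QI}. So $\cD g$ is entire. All the coefficients of $\cD$ have $v_\xi=0$, and hence $\cD g$ is supported on $\Pi$.

Now let $1\le m\le k$. We claim that $\cD_\pi g=T_{m\beta}\cD_{s_\beta\pi}g$ on $q^mx^\beta=1$. On this divisor $xq^{m\beta}=s_\beta x$. Unless $(m,\pi)=(1,\beta)$, the coefficients are regular there, and the claim reduces to
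\[
A_\pi\,(T_\pi g-T_{s_\beta\pi+m\beta}\,g)=0.
\]
This follows from \eqref{shift}, except when $m=k$ and $(\pi,\beta)<0$, or $m=k-1$ and $\pi=-\beta$. In both exceptional cases $A_\pi$ vanishes on the divisor.

For $(m,\pi)=(1,\beta)$ we use \eqref{Dbeta} and its analogue for $-\beta$. The second terms match by \eqref{QI}. The first terms to be compared are
\[
A_\beta(x)\,(T_\beta g-g)\qquad\text{and}\qquad-A_\beta\bigl(s_\beta(xq^\beta)\bigr)(T_\beta g-g).
\]
The map $x\mapsto s_\beta(xq^\beta)$ is a reflection in the divisor. So the two coefficients have the same residue, while $T_\beta g-g$ vanishes on the divisor. This proves the claim. Summation over $\pi$ gives \eqref{QI} for $\cD g$.
\end{proof}

\begin{thm}\label{thm:stat}
Let $t$ be generic, and put $F^0=\sum_{n\ge0}F_{n\delta}\,p^n$. All the coefficients of $F/F^0$ are regular at $\kappa=1$. The series $\Psi=(F/F^0)|_{\kappa=1}$ satisfies
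\[
\cD\Psi=\mathcal E\,\Psi,\qquad\mathcal E\in\C(q,t,\bar z)[[p]],
\]
where the coefficients of $\cD$ are expanded in $x_0,\dots,x_r$.
\end{thm}

\begin{proof}
Let $t=q^k$ with $k\ge2$. The series $F/F^0$ is quasi-invariant and supported on $\Pi$. Its coefficient of $p^n$ is $1$ for $n=0$, and $0$ otherwise. By Lemma \ref{lem:string}(ii) it is regular at $\kappa=1$. Let $\mathcal E$ be the sum of those terms of $\cD\Psi$ which are powers of $p$. By Lemmas \ref{lem:D} and \ref{lem:string}(i), we have $\cD\Psi-\mathcal E\Psi=0$.

The coefficients of $F/F^0$ are Laurent polynomials in $t$, and so are those of $(1-t^{h-1})\cD$. Both assertions therefore extend to generic $t$.
\end{proof}

The three theorems have a common explanation. The geometry provides conditions on $J$ along the walls $z^\beta\in q^\Z$, and Proposition \ref{prop:BA} transfers them to the walls $x^\beta\in q^\Z$. That the two sets of conditions have the same form is the duality. In the variable $x$ the walls are periodic with respect to $p$, so that the conditions can be read on a product of elliptic curves. Expanding in $\bar z$ we then find Jacobi forms, and putting $\kappa=1$ we find the eigenfunctions of an elliptic difference operator.

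\begin{thebibliography}{HIKLV}

\bibitem[Br]{Br}
A.~Braverman, {\it Instanton counting via affine Lie algebras I: equivariant $J$-functions of (affine) flag manifolds and Whittaker vectors}, CRM Proc. Lecture Notes {\bf 38} (2004) 113--132.

\bibitem[BrFi]{BrFi}
A.~Braverman, M.~Finkelberg, {\it Finite difference quantum Toda lattice via equivariant $K$-theory}, Transform. Groups {\bf 10} (2005) 363--386.

\bibitem[BFG]{BFG}
A.~Braverman, M.~Finkelberg, D.~Gaitsgory, {\it Uhlenbeck spaces via affine Lie algebras}, Progr. Math. {\bf 244} (2006) 17--135.

\bibitem[BFS]{BFS}
A.~Braverman, M.~Finkelberg, J.~Shiraishi, {\it Macdonald polynomials, Laumon spaces and perverse coherent sheaves}, arXiv:1206.3131.

\bibitem[BSY]{BSY}
J.-P.~Brasselet, J.~Sch\"urmann, S.~Yokura, {\it Hirzebruch classes and motivic Chern classes for singular spaces}, J. Topol. Anal. {\bf 2} (2010) 1--55.

\bibitem[Cha]{Cha}
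O.~Chalykh, {\it Macdonald polynomials and algebraic integrability}, Adv. Math. {\bf 166} (2002) 193--259.

\bibitem[Che]{Che}
I.~Cherednik, {\it Difference-elliptic operators and root systems}, Int. Math. Res. Not. (1995), no.~1, 43--58.

\bibitem[DK]{DK}
P.~Di Francesco, R.~Kedem, {\it The non-stationary $\widehat{\mathfrak{gl}}_N$ affine Laumon function and its difference equation}, arXiv:2611.17719.

\bibitem[DN]{DN}
Z.~Duan, J.~Nahmgoong, {\it Bootstrapping ADE M-strings}, JHEP {\bf 02} (2021) 057.

\bibitem[FJM]{FJM}
B.~Feigin, M.~Jimbo, T.~Miwa, {\it Gelfand-Zetlin basis, Whittaker vectors and a bosonic formula for the $\mathfrak{sl}_{n+1}$ principal subspace}, arXiv:0907.2045.

\bibitem[FOS]{FOS}
M.~Fukuda, Y.~Ohkubo, J.~Shiraishi, {\it Non-stationary Ruijsenaars functions for $\kappa=t^{-1/N}$ and intertwining operators of Ding-Iohara-Miki algebras}, SIGMA {\bf 16} (2020) 116.

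\bibitem[Gi]{Gi}
A.~Givental, {\it Permutation-equivariant quantum $K$-theory II. Fixed point localization}, preprint (2015).

\bibitem[GL]{GL}
A.~Givental, Y.-P.~Lee, {\it Quantum $K$-theory on flag manifolds, finite-difference Toda lattices and quantum groups}, Invent. Math. {\bf 151} (2003) 193--219.

\bibitem[HIKLV]{HIKLV}
B.~Haghighat, A.~Iqbal, C.~Koz\c caz, G.~Lockhart, C.~Vafa, {\it M-strings}, Comm. Math. Phys. {\bf 334} (2015) 779--842.

\bibitem[Ka]{Ka}
M.~Kashiwara, {\it The flag manifold of Kac-Moody Lie algebra}, in: Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins Univ. Press (1989) 161--190.

\bibitem[KT]{KT}
M.~Kashiwara, T.~Tanisaki, {\it Kazhdan-Lusztig conjecture for affine Lie algebras with negative level}, Duke Math. J. {\bf 77} (1995) 21--62.

\bibitem[KH]{KH}
Y.~Komori, K.~Hikami, {\it Affine $R$-matrix and the generalized elliptic Ruijsenaars models}, Lett. Math. Phys. {\bf 43} (1998) 335--346.

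\bibitem[Neg]{Neg}
A.~Negu\c t, {\it Affine Laumon spaces and integrable systems}, arXiv:1112.1756.

\bibitem[Ne]{Ne}
N.~Nekrasov, {\it Seiberg-Witten prepotential from instanton counting}, Adv. Theor. Math. Phys. {\bf 7} (2003) 831--864.

\bibitem[NS]{NS}
N.~Nekrasov, S.~Shatashvili, {\it Quantization of integrable systems and four dimensional gauge theories}, arXiv:0908.4052.

\bibitem[Po]{Po}
R.~Poghossian, {\it Recursion relations in CFT and $\mathcal N=2$ SYM theory}, JHEP {\bf 12} (2009) 038.

\bibitem[ST]{ST}
H.~Shimizu, Y.~Tachikawa, {\it Anomaly of strings of 6d $\mathcal N=(1,0)$ theories}, JHEP {\bf 11} (2016) 165.

\bibitem[Sh]{Sh}
J.~Shiraishi, {\it Affine screening operators, affine Laumon spaces and conjectures concerning non-stationary Ruijsenaars functions}, J. Integrable Syst. {\bf 4} (2019) xyz010.

\bibitem[To]{To}
B.~To\"en, {\it Th\'eor\`emes de Riemann-Roch pour les champs de Deligne-Mumford}, $K$-Theory {\bf 18} (1999) 33--76.

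\bibitem[VW]{VW}
C.~Vafa, E.~Witten, {\it A strong coupling test of $S$-duality}, Nucl. Phys. B {\bf 431} (1994) 3--77.

\end{thebibliography}
\end{document}
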